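\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\vph}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title{Simultaneous non-vanishing of two triple product $L$--functions at the central point}
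\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1,\dots,\pi_4$ be cuspidal representations of $\GL(2)$ over a number field, such that the central characters of $\pi_1,\pi_2$, and those of $\pi_3,\pi_4$, are inverse to each other. We prove that $L(1/2,\pi\otimes\pi_1\otimes\pi_2)\,L(1/2,\pi\otimes\pi_3\otimes\pi_4)\neq0$ for infinitely many cuspidal representations $\pi$ of $\PGL(2)$. One may prescribe supercuspidal components of $\pi$ at any finite non-empty set of good places and keep $\pi$ unramified at the remaining good places. In particular, any two self-dual cusp forms on $\GL(3)$ have infinitely many common $\PGL(2)$ twists with non-zero central value. The results are unconditional and apply to Maass forms.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Introduction to the problem}
Let $\pi_1,\dots,\pi_4$ be unitary cuspidal automorphic representations of $\GL(2)$ over a number field $F$, whose central characters satisfy
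\begin{equation}\label{eq: central}
\omega_1\omega_2=\omega_3\omega_4=1 .
\end{equation}
Every cuspidal representation $\pi$ of $\PGL(2)$ then gives two self-dual $L$--functions of degree $8$, namely $L(s,\pi\otimes\pi_1\otimes\pi_2)$ and $L(s,\pi\otimes\pi_3\otimes\pi_4)$. We ask whether one can choose $\pi$ so that neither vanishes at the centre, and we show that this is always possible.

\begin{theorem*}
There are infinitely many cuspidal automorphic representations $\pi$ of $\PGL(2)$ over $F$ such that
\begin{equation}\label{eq: goal}
L(1/2,\pi\otimes\pi_1\otimes\pi_2)\,L(1/2,\pi\otimes\pi_3\otimes\pi_4)\neq0 .
\end{equation}
\end{theorem*}

Theorem \ref{Thm: main} is a sharper version, which controls the ramification of $\pi$. For instance, given four Hecke--Maass cusp forms for $\mathrm{SL}_2(\Z)$ and any prime $p$, it yields infinitely many newforms of level $p^2$, holomorphic or Maass, satisfying \eqref{eq: goal}. The case $\pi_2=\tilde\pi_1$, $\pi_4=\tilde\pi_3$ gives the simultaneous non-vanishing of two $\GL(3)\times\GL(2)$ $L$--functions together with $L(1/2,\pi)$; see Corollary \ref{Cor: GL3}.

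Questions of this type are usually approached through an asymptotic formula for a moment. In \cite{MVK}, Michel and VanderKam obtained in this way the simultaneous non-vanishing of three character twists of a newform of prime level. Khan \cite{Khan} treated the product $L(1/2,\pi\otimes\Pi)L(1/2,\pi)$ for a fixed form $\Pi$ on $\GL(3)$. Blomer, Li and Miller \cite{BLM} treated $L(1/2,\pi\otimes\Pi)$ for a fixed self-dual $\Pi$ on $\GL(4)$, and Hoffstein and Lee \cite{HL} treated a product of two $\GL(2)\times\GL(2)$ $L$--functions.

For a single triple product, non-vanishing results follow from the exact averages of Feigon and Whitehouse \cite{FW} and from Prasad's globalisation of local periods \cite{Prasad}. The work closest to ours is that of Zacharias \cite{Zac}. He studies the first moment of $L(1/2,\pi\otimes\pi_1\otimes\pi_2)$ over a number field, and deduces that $L(1/2,\pi\otimes\mathrm{Sym}^2\pi_1)L(1/2,\pi)\ne0$ for many $\pi$ of prime conductor.

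In all of these results the product of $L$--functions has degree at most $8$, as in the fourth moment of $L(1/2,\pi)$. The product \eqref{eq: goal} has degree $16$, so its mean value is comparable to an eighth moment. To our knowledge, the existence of even one $\pi$ satisfying \eqref{eq: goal} was not known in general, for example for four distinct Maass forms of level one.

We do not evaluate a moment of $L$--functions. Instead we compare the spectral expansions of the two sides of
\begin{equation}\label{eq: identity}
\int(\vph_1\vph_2)(\vph_3\vph_4)=\int(\vph_1\vph_3)(\vph_2\vph_4),\qquad \vph_i\in\pi_i .
\end{equation}
This regrouping is familiar from work on subconvexity by Bernstein and Reznikov \cite{BR,Rez}, Venkatesh \cite{Ven}, and Michel and Venkatesh \cite{MV}, and it also underlies \cite{Zac}. In those applications $\pi_3=\tilde\pi_1$ and $\pi_4=\tilde\pi_2$. One can then make the left-hand side a sum of squares, and the constant function supplies a main term on the right. For four unrelated forms there is neither positivity nor a main term. Our substitute is the continuous spectrum of the right-hand side, which is explicit and cannot be cancelled by the discrete spectrum.

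\subsection{Overview of the proof}
We apply a Hecke operator $h$ to the product $\vph_1\vph_2$. At a finite set of places $S$ it projects onto given supercuspidal representations, and at some auxiliary places it annihilates any given finite list of $\pi$. If only finitely many $\pi$ have the required properties, then by a theorem of Harris and Kudla \cite{HK} we can choose $h$ so that
\begin{equation}\label{eq: intro vanishing}
\int R(h)(\vph_1\vph_2)\cdot\vph_3\vph_4=0 ,
\end{equation}
whatever the components of the $\vph_i$ at a set of places $\Sigma$ containing the archimedean ones.

We regroup \eqref{eq: intro vanishing} as in \eqref{eq: identity} and translate $\vph_1\vph_3$ at the places in $\Sigma$. This shows that a spectral measure vanishes, and so its atomic and continuous parts vanish separately (Proposition \ref{Prop: continuous}). The same principle is used in comparisons of trace formulae, for example in \cite{Lan}. We are left with a finite linear relation among the functions
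\[
\frac{L(1/2,\pi_1\otimes\pi_3\otimes\chi^{-1})\,L(1/2,\pi_2\otimes\pi_4\otimes\chi)}{\lvert L(1,\omega_1\omega_3\chi^{-2})\rvert^2}\times(\text{local weights}),
\]
where $\chi$ moves along finitely many lines of Hecke characters.

It remains to show that no such relation holds. In Proposition \ref{Prop: supercuspidal} we prove that the weights at $S$ can be made non-zero. In Proposition \ref{Prop: Hecke} we compute the weights at the auxiliary places. They distinguish the different lines of characters, so we can isolate a single non-zero term without allowing $\pi$ any further ramification.

\section{Notation and Preliminaries}
\subsection{Notations}
We write $\A$ for the adeles of $F$ and fix a non-trivial character $\psi=\prod_v\psi_v$ of $F\backslash\A$. At a finite place $v$, the ring of integers is $\oo_v$, a uniformizer is $\varpi_v$, and the residue field has $q_v$ elements. A superscript $T$ on an $L$--function means that the factors at the places in $T$ are omitted.

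Hecke characters are always unitary, and we put $\chi_t=\chi\lvert\cdot\rvert^{it}$. The group of Hecke characters is a countable disjoint union of lines $\{\chi_t:t\in\R\}$. Its Haar measure is a fixed multiple of $\mathrm{d}t$ on each line.

We use the bound $\theta=7/64$ towards the Ramanujan conjecture for $\GL(2)$ over $F$ \cite{BB}. Since $3\theta<1/2$, the local factors of triple product $L$--functions are finite and non-zero at $1/2$. Hence the statements about non-vanishing below are the same for complete and for partial $L$--functions.

\subsection{Matrix groups}
Let $G=\GL_2$, $\Gb=\PGL_2$ and $\X=\Gb(F)\backslash\Gb(\A)$. Right translation is denoted by $R$. We put
\[
n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\qquad N=\{n(x)\},
\]
and give the standard maximal compact subgroup $K_v$ volume one. On $N(F_v)\backslash\Gb(F_v)$ we use the measure $\lvert y\rvert^{-1}\mathrm{d}^\times y\dd k$ in the coordinates $a(y)k$. For a finite set of places $\Sigma$ we write $G_\Sigma=\prod_{v\in\Sigma}G(F_v)$.

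For finite $v$, let $\mathrm{T}_v$ be the characteristic function of $K_va(\varpi_v)K_v$ in $\Gb(F_v)$, normalised to have integral one. In an expression $\mathrm{T}_v-c$, the constant $c$ stands for $c$ times the normalised characteristic function of $K_v$. If $\tau$ is an unramified representation of $\Gb(F_v)$ with Satake parameters $z^{\pm1}$, then $\mathrm{T}_v$ acts on its spherical vector by
\begin{equation}\label{eq: m}
m(\tau)=\kappa_v\lambda(\tau),\qquad\lambda(\tau)=z+z^{-1},\qquad\kappa_v=\frac{q_v^{1/2}}{q_v+1}<\frac12 .
\end{equation}

\subsection{Automorphic representations}
Throughout, $\pi_1,\dots,\pi_4$ are unitary cuspidal representations of $G(\A)$ satisfying \eqref{eq: central}, and $\omega=\omega_1\omega_3$. Let $V$ be the span of the tensors $\vph=\vph_1\otimes\vph_2\otimes\vph_3\otimes\vph_4$ with $\vph_i\in\pi_i$ smooth and factorable. We define a linear form on $V$ by
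\[
\cP(\vph)=\int_\X\vph_1\vph_2\vph_3\vph_4 .
\]
For $g\in G(\A)$, let $g_{12}$ and $g_{13}$ be the operators on $V$ which translate the two indicated factors by $g$. By \eqref{eq: central}, $g_{12}$ depends only on the image of $g$ in $\Gb(\A)$. If $h$ is a locally constant, compactly supported function on a finite product of non-archimedean groups $\Gb(F_v)$, we put $h_{12}=\int h(g)g_{12}\dd g$. On any given vector this integral is a finite sum, and
\[
\cP(h_{12}\vph)=\int_\X R(h)(\vph_1\vph_2)\cdot\vph_3\vph_4 .
\]
The same notation is used locally.

We need one direction of Jacquet's conjecture, proved by Harris and Kudla \cite{HK}. If $\pi,\pi',\pi''$ are cuspidal representations of $G(\A)$ whose central characters have trivial product, then
\begin{equation}\label{eq: HK}
\int_\X\phi\,\phi'\phi''\neq0\ \text{ for some }\phi\in\pi,\ \phi'\in\pi',\ \phi''\in\pi''\quad\Longrightarrow\quad L(1/2,\pi\otimes\pi'\otimes\pi'')\ne0 .
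\end{equation}
By continuity, it does not matter whether the vectors here are smooth or $K$-finite.

\subsection{Whittaker model}\label{sec: Whittaker}
Let $\cW(\tau)=\cW(\tau,\psi_v)$ be the smooth Whittaker model of a generic irreducible representation $\tau$ of $G(F_v)$. We use the following standard facts; see \cite{JL} and \cite[Section 3.2]{MV}. The Kirillov functions $y\mapsto W(a(y))$ include all of $C_c^\infty(F_v^\times)$. Since $1/2-\theta>1/3$, every $W\in\cW(\pi_{i,v})$ satisfies
\begin{equation}\label{eq: Whittaker bound}
W(a(y)k)\ll_{W,A}\lvert y\rvert^{1/3}(1+\lvert y\rvert)^{-A}\qquad(k\in K_v,\ A>0).
\end{equation}

Now let $v$ be finite and let $\tau$ have trivial central character. If $\tau$ is supercuspidal, its Whittaker functions have compact support in $N(F_v)\backslash\Gb(F_v)$. If $\tau$ is unramified, then $W(a(y))$ depends only on $\lvert y\rvert$ for small $y$, and $w_n=q_v^{n/2}W(a(\varpi_v^n))$ satisfies
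\begin{equation}\label{eq: recurrence}
w_{n+1}+w_{n-1}=\lambda(\tau)w_n\qquad\text{for all large }n .
\end{equation}
Every solution of this recurrence arises from some $W$.

\subsection{Local Rankin--Selberg integrals}
For a unitary character $\chi$, local or global, put $\chi^*=\omega\chi^{-1}$ and let $\cI(\chi)$ be the representation of $G$ unitarily induced from $(\chi,\chi^*)$. Locally it is irreducible, and $\cI(\chi)\cong\cI(\chi')$ if and only if $\chi'\in\{\chi,\chi^*\}$. Its dual $\cI(\chi)^\vee$ is induced from the inverse characters, with the invariant pairing $(f,f')=\int_{K_v}ff'$.

For two Whittaker functions at $v$, set
\[
Z_\chi(W,W')(g)=\int_{F_v^\times}W(a(y)g)\,W'(a(-y)g)\,\chi^{-1}(y)\lvert y\rvert^{-1/2}\dd^\times y .
\]
Let $\bW=W_1\otimes W_2\otimes W_3\otimes W_4$ with $W_i\in\cW(\pi_{i,v})$. By \eqref{eq: Whittaker bound}, the integrals $Z_\chi(W_1,W_3)$ and $Z_{\chi^{-1}}(W_2,W_4)$ converge absolutely. They define $G(F_v)$-equivariant bilinear maps to $\cI(\chi)$ and $\cI(\chi)^\vee$ respectively. We put
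\begin{equation}\label{eq: local form}
\cP_v^\chi(\bW)=\big(Z_\chi(W_1,W_3),\,Z_{\chi^{-1}}(W_2,W_4)\big)
\end{equation}
and extend by linearity. For a Hecke character $\chi$ we write $\cP_v^\chi$ for $\cP_v^{\chi_v}$. Again by \eqref{eq: Whittaker bound}, the function $t\mapsto\cP_v^{\chi_t}(\bW)$ is holomorphic for $\lvert\mathrm{Im}\,t\rvert<1/6$.

\begin{lemma}\label{Lem: local nonzero}
For every place $v$ and every unitary character $\chi$ of $F_v^\times$, the form $\cP^\chi_v$ is non-zero.
\end{lemma}
\begin{proof}
With compactly supported Kirillov functions we can arrange that $Z_\chi(W_1,W_3)(1)\ne0$ and $Z_{\chi^{-1}}(W_2,W_4)(1)\neq0$. The vectors $Z_\chi(W_1,W_3)$ therefore span a non-zero invariant subspace of $\cI(\chi)$, which is dense by irreducibility. So one of them pairs non-trivially with $Z_{\chi^{-1}}(W_2,W_4)$.
\end{proof}

\subsection{Spectral decomposition}
The products $\vph_1\vph_3$ and $\overline{\vph_2\vph_4}$ are smooth and rapidly decreasing. Both lie in the space $L^2(\omega)$ of square-integrable automorphic functions with central character $\omega$. The spectral decomposition of this space \cite{GJ} gives
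\begin{equation}\label{eq: spectral}
\cP(\vph)=\cP^{\mathrm{disc}}(\vph)+\int\cP^\chi(\vph)\dd\chi,\qquad
\cP^\chi(\vph)=\sum_f\int_\X\vph_1\vph_3\,\overline{\mathrm{Eis}(f)}\int_\X\mathrm{Eis}(f)\,\vph_2\vph_4 .
\end{equation}
Here $\cP^{\mathrm{disc}}$ is the contribution of the countably many cuspidal and one-dimensional representations, $\mathrm{d}\chi$ is a Haar measure on the Hecke characters, and $f$ runs over an orthonormal basis of $\cI(\chi)$. The functional equation of the Eisenstein series gives $\cP^{\chi^*}=\cP^\chi$.

Let $T$ be a finite set of places containing the archimedean ones. Suppose that the components of the $\vph_i$ outside $T$ are fixed non-zero spherical vectors, and that at $v\in T$ their Whittaker functions form the tensor $\bW_v$. Both integrals over $\X$ in \eqref{eq: spectral} are Rankin--Selberg integrals. Unfolding them and inserting the unramified computation (\cite{Jac}, \cite[Section 4.4]{MV}), we get
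\begin{equation}\label{eq: factorisation}
\cP^\chi(\vph)=D^T(\chi)\prod_{v\in T}\cP_v^\chi(\bW_v).
\end{equation}
Here $D^T(\chi)=0$ if $\chi$ is ramified outside $T$, and otherwise
\[
D^T(\chi)=c\,\frac{L^T(1/2,\pi_1\otimes\pi_3\otimes\chi^{-1})\,L^T(1/2,\pi_2\otimes\pi_4\otimes\chi)}{\lvert L^T(1,\omega\chi^{-2})\rvert^2},
\]
with $c\neq0$ independent of $\chi$. In the second case $t\mapsto D^T(\chi_t)$ is real-analytic, because Hecke $L$--functions have no zeros on $\mathrm{Re}(s)=1$. It is not identically zero, because each $L$--function is the continuation of a convergent Euler product.

\subsection{Central characters}\label{sec: central}
Let $v$ be a finite place at which all $\pi_i$ are unramified. Choose unramified unitary characters $\nu_i$ of $F_v^\times$ with $\nu_i^2=\omega_{i,v}$ and $\nu_1\nu_2=\nu_3\nu_4=1$. Then $\tau_i=\pi_{i,v}\otimes\nu_i^{-1}$ has trivial central character. Write $W_i=W_i^0\cdot(\nu_i\circ\det)$ and $\chi^0=\chi(\nu_1\nu_3)^{-1}$. Then
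\[
\cP_v^\chi(\bW)=\cP_v^{\chi^0}(\bW^0),
\]
and the map $\bW\mapsto\bW^0$ commutes with every $g_{12}$. In local calculations at $v$ we may therefore replace $\pi_{i,v}$ by $\tau_i$ and $\chi$ by $\chi^0$.

\subsection{Main Theorem}
The precise form of our result is the following.

\begin{theorem}\label{Thm: main}
Let $\pi_1,\dots,\pi_4$ be unitary cuspidal representations of $\GL_2(\A)$ satisfying \eqref{eq: central}. Let $\Sigma$ be a finite set of places containing the archimedean places and those at which some $\pi_i$ is ramified, and suppose that the ring of $\Sigma$-integers of $F$ is principal. Let $S$ be a non-empty finite set of places disjoint from $\Sigma$, and for $v\in S$ let $\sigma_v$ be any irreducible supercuspidal representation of $\PGL_2(F_v)$. Then there are infinitely many cuspidal representations $\pi$ of $\PGL_2(\A)$ such that
\begin{itemize}
\item $\pi_v\cong\sigma_v$ for all $v\in S$,
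\item $\pi_v$ is unramified for all $v\notin\Sigma\cup S$,
\item $L(1/2,\pi\otimes\pi_1\otimes\pi_2)\,L(1/2,\pi\otimes\pi_3\otimes\pi_4)\neq0$.
\end{itemize}
\end{theorem}

A suitable $\Sigma$ always exists, since the class group is finite. For forms of level one over $\Q$ we may take $\Sigma=\{\infty\}$, and then the conductor of $\pi$ is determined by the $\sigma_v$. If one of the two pairs is holomorphic, no supercuspidal place is needed.

\begin{theorem}\label{Thm: level one}
Let $f_1,\dots,f_4$ be Hecke cusp forms for $\mathrm{SL}_2(\Z)$, where $f_1,f_2$ are holomorphic and each of $f_3,f_4$ is holomorphic or Maass. Then there are infinitely many normalised holomorphic Hecke cusp forms $f$ for $\mathrm{SL}_2(\Z)$ with
\[
L(1/2,f\otimes f_1\otimes f_2)\,L(1/2,f\otimes f_3\otimes f_4)\ne0 .
\]
\end{theorem}

When the triple products factor, we obtain more than two non-vanishing values.

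\begin{corollary}\label{Cor: GL3}
Let $\Pi_1,\Pi_2$ be self-dual cuspidal representations of $\GL_3(\A)$ with central characters $\eta_1,\eta_2$. Then there are infinitely many cuspidal representations $\pi$ of $\PGL_2(\A)$ with
\[
L(1/2,\pi\otimes\Pi_1)\,L(1/2,\pi\otimes\Pi_2)\,L(1/2,\pi\otimes\eta_1)\,L(1/2,\pi\otimes\eta_2)\neq0 .
\]
\end{corollary}

\begin{corollary}\label{Cor: twists}
Let $\eta_1,\dots,\eta_6$ be Hecke characters of $F$ with $\eta_j^2=1$. Then there are infinitely many cuspidal representations $\pi$ of $\PGL_2(\A)$ with $L(1/2,\pi\otimes\eta_j)\ne0$ for all $j$.
\end{corollary}

\begin{remark}
The proof is qualitative. It gives no lower bound for the number of such $\pi$ of bounded analytic conductor, and in Theorem \ref{Thm: main} it says nothing about $\pi_v$ for $v\in\Sigma$. It also does not produce a $\pi$ of level one when all four $\pi_i$ are Maass forms, because we need some place to remove the Eisenstein spectrum from $\vph_1\vph_2$.
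\end{remark}

\section{Proof of the Main Theorem}
In this section we assume Propositions \ref{Prop: continuous}, \ref{Prop: Hecke} and \ref{Prop: supercuspidal}. They are proved in the last three sections.

\subsection{Set-up}
For each $v\in S$, Proposition \ref{Prop: supercuspidal} provides a function $h_v$, a tensor $\bW_v$ and a unitary character $\chi'_v$ with two properties. The function $h_v$ annihilates every irreducible unitary representation other than $\sigma_v$, and
\[
\cP_v^{\chi_v'}\big((h_v)_{12}\bW_v\big)\neq0 .
\]
The compact group $\prod_{v<\infty}\oo_v^\times$ embeds in $F^\times\backslash\A^\times$, so its characters extend to Hecke characters. We fix a Hecke character $\chi$ which agrees with $\chi'_v$ on $\oo_v^\times$ for $v\in S$ and is unramified at all other finite places.

For $v\in\Sigma$ we use Lemma \ref{Lem: local nonzero} to choose $\bW_v$ with $\cP_v^\chi(\bW_v)\neq0$. Outside $\Sigma\cup S$ we take spherical vectors. This defines a pure tensor $\vph\in V$, and we put
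\[
h_S=\bigotimes_{v\in S}h_v,\qquad u=(h_S)_{12}\,\vph .
\]
Apply \eqref{eq: factorisation} to $\cP^{\chi_t}(u)$ with $T=\Sigma\cup S$. Every factor is real-analytic in $t$ and not identically zero; at $v\in S$ this holds because $(\chi_t)_v=\chi_v'$ for some $t$. Therefore
\begin{equation}\label{eq: nonzero}
t\mapsto\cP^{\chi_t}(u)\quad\text{is real-analytic and not identically zero.}
\end{equation}

Finally, for a finite set of places $P$ disjoint from $\Sigma\cup S$ and complex numbers $c_p$, we consider the test function
\begin{equation}\label{eq: test function}
h=h_S\otimes\bigotimes_{p\in P}(\mathrm{T}_p-c_p).
\end{equation}

\subsection{Calculations on the spectral side}
We call a cuspidal representation $\pi$ \emph{good} if it has the three properties listed in Theorem \ref{Thm: main}.

\begin{lemma}\label{Lem: spectral side}
If $\cP(h_{12}g_{13}\vph)\neq0$ for some $g\in G_\Sigma$, then there is a good $\pi$ with $m(\pi_p)\ne c_p$ for all $p\in P$.
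\end{lemma}
\begin{proof}
Write $g_{13}\vph=\phi_1\otimes\phi_2\otimes\phi_3\otimes\phi_4$ and $\Phi=\phi_1\phi_2\in L^2(\X)$. Since $S$ is non-empty, $R(h)$ annihilates the continuous and the one-dimensional spectrum. Hence
\[
\cP(h_{12}g_{13}\vph)=\sum_{\pi\ \mathrm{cuspidal}}\int_\X\big(\pi(h)\Phi_\pi\big)\,\phi_3\phi_4 ,
\]
where $\Phi_\pi$ is the projection of $\Phi$ to $\pi$. Take a $\pi$ whose term is non-zero. The function $\Phi$ is $K_v$-invariant for $v\notin\Sigma\cup S$, so $\pi$ is unramified at these places. From $\pi(h)\neq0$ we get $\pi_v\cong\sigma_v$ for $v\in S$ and $m(\pi_p)\neq c_p$ for $p\in P$. Both $\phi_1\phi_2$ and $\overline{\phi_3\phi_4}$ have non-zero projection to $\pi$, and $\overline\pi=\pi$. By \eqref{eq: HK}, both central values are non-zero.
\end{proof}

\subsection{Calculations on the period side}
Let $\Xi$ be the group of Hecke characters that are trivial on $F_v^\times$ for every $v\in\Sigma$. Its elements have finite order. The class group of the ring of $\Sigma$-integers is
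\[
\A^\times\Big/F^\times\prod_{v\in\Sigma}F_v^\times\prod_{v\notin\Sigma}\oo_v^\times ,
\]
and it is trivial by assumption. So every $\xi\neq1$ in $\Xi$ is ramified at some place outside $\Sigma$.

Let $\Xi_0$ be the set of $\xi\in\Xi$ for which $t\mapsto\cP^{\xi\chi_t}(u)$ is not identically zero. It is finite by Proposition \ref{Prop: continuous}, and it contains $1$ by \eqref{eq: nonzero}. Its elements are unramified outside $\Sigma\cup S$ by \eqref{eq: factorisation}.

We now apply \eqref{eq: factorisation} with $T=\Sigma\cup S\cup P$ to both $u$ and $h_{12}\vph$. With the weights $\rho_p$ of Proposition \ref{Prop: Hecke}, we obtain for every Hecke character $\mu$
\begin{equation}\label{eq: weights}
\cP^{\mu}(h_{12}\vph)=\cP^{\mu}(u)\prod_{p\in P}\big(\rho_p(\mu)-c_p\big),
\end{equation}
where both sides are zero if $\mu$ is ramified at a place of $P$.

Suppose that $\cP(h_{12}g_{13}\vph)=0$ for all $g\in G_\Sigma$. The operators $h_{12}$ and $g_{13}$ commute, since they act at different places. Proposition \ref{Prop: continuous} therefore applies to $h_{12}\vph$, and together with \eqref{eq: weights} it gives
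\begin{equation}\label{eq: relation}
\sum_{\xi\in\Xi_0}\cP^{\xi\chi_t}(u)\prod_{p\in P}\big(\rho_p(\xi\chi_t)-c_p\big)=0\qquad\text{for all }t\in\R .
\end{equation}

\subsection{Proof of the Theorems}
\begin{proof}[Proof of Theorem \ref{Thm: main}]
Suppose that there are only finitely many good representations $\pi^{(1)},\dots,\pi^{(r)}$, where $r\ge0$. By Proposition \ref{Prop: Hecke} (ii) and (iii), we can choose distinct places outside $\Sigma\cup S$, denoted $p_j$ for $1\le j\le r$ and $p_\xi$ for $\xi\in\Xi_0\setminus\{1\}$, such that as functions of $t$
\begin{itemize}
\item $\rho_{p_j}(\chi_t)$ is not constant,
\item $\rho_{p_\xi}(\chi_t)-\rho_{p_\xi}(\xi\chi_t)$ is not identically zero.
\end{itemize}
Let $P$ be the set of these places. In \eqref{eq: test function} take $c_{p_j}=m(\pi^{(j)}_{p_j})$, and leave the $c_{p_\xi}$ arbitrary. No good $\pi$ satisfies $m(\pi_p)\neq c_p$ for all $p\in P$. So Lemma \ref{Lem: spectral side} shows that $\cP(h_{12}g_{13}\vph)=0$ for all $g\in G_\Sigma$.

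Thus \eqref{eq: relation} holds for every $t$ and every choice of the $c_{p_\xi}$. For a given $t$ we choose $c_{p_\xi}=\rho_{p_\xi}(\xi\chi_t)$. All terms with $\xi\ne1$ disappear, and we find that
\[
\cP^{\chi_t}(u)\prod_{j=1}^r\big(\rho_{p_j}(\chi_t)-c_{p_j}\big)\prod_{\xi\in\Xi_0\setminus\{1\}}\big(\rho_{p_\xi}(\chi_t)-\rho_{p_\xi}(\xi\chi_t)\big)=0\qquad\text{for all }t\in\R .
\]
The left-hand side is a finite product of real-analytic functions, none of which is identically zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: level one}]
Let $\pi_i$ be generated by $f_i$. We follow the same steps with $\Sigma=\{\infty\}$ and $S=\emptyset$, replacing $G_\Sigma$ by the group $G^+$ of real matrices of positive determinant.

For $i=1,2$, the discrete series $\cW(\pi_{i,\infty})$ splits under $G^+$ into two irreducible summands. Let $\cW_i^+$ be the one whose functions vanish outside $G^+$. Its Kirillov functions include $C_c^\infty(\R_{>0})$. The $\mathrm{SO}(2)$-weights occurring in $\cW_1^+$ and $\cW_2^+$ all have the same sign. We only use tensors $\vph$ which are spherical at the finite places and have $W_{i,\infty}\in\cW_i^+$ for $i=1,2$. This condition is preserved by $g_{13}$ for $g\in G^+$.

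For such a tensor the constant term of $\vph_1\vph_2$ is
\[
\sum_{\alpha\in\Q^\times}W_{\vph_1}(a(\alpha)g)\,W_{\vph_2}(a(-\alpha)g)=0 ,
\]
because in each term one of the two arguments has negative determinant at infinity. So $\vph_1\vph_2$ lies in the cuspidal spectrum. The projections of these products to a cuspidal $\pi$ span a $G^+$-invariant space whose weights have a single sign. Principal and complementary series of $\PGL_2(\R)$ are irreducible under $G^+$ and contain all even weights. Hence this space is zero unless $\pi_\infty$ is a discrete series. The proof of Lemma \ref{Lem: spectral side} now applies, with good representations being those generated by the forms $f$ in the theorem.

Suppose there are only finitely many of them, and choose $p_j$ and $c_{p_j}$ as above. With $h=\bigotimes_j(\mathrm{T}_{p_j}-c_{p_j})$ we get $\cP(g_{13}h_{12}\vph)=0$ for all $g\in G^+$. By Remark \ref{Rem: plus}, the sum of $\cP^{\xi\lvert\cdot\rvert^{it}}(h_{12}\vph)$ over all $\xi$ of finite order is zero. Every $\xi\neq1$ is ramified at a finite place, so by \eqref{eq: factorisation} and \eqref{eq: weights} this reads
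\[
D^{\{\infty\}}(\lvert\cdot\rvert^{it})\,\cP_\infty^{\lvert\cdot\rvert^{it}}(\bW_\infty)\prod_j\big(\rho_{p_j}(\lvert\cdot\rvert^{it})-c_{p_j}\big)=0\qquad\text{for all }t\in\R .
\]
However, $\cI(\lvert\cdot\rvert^{it})_\infty$ is irreducible under $G^+$. So the proof of Lemma \ref{Lem: local nonzero} gives a tensor $\bW_\infty$ with $W_1\in\cW_1^+$ and $W_2\in\cW_2^+$ for which the second factor is not identically zero. We reach the same contradiction as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: GL3}]
By Ramakrishnan's description of self-dual cusp forms on $\GL(3)$ \cite{Ram14}, we have $\Pi_j\cong\mathrm{Ad}(\tau_j)\otimes\eta_j$ for unitary cuspidal representations $\tau_j$ of $G(\A)$, and $\eta_j^2=1$. Apply Theorem \ref{Thm: main} to $\tau_1,\ \tilde\tau_1\otimes\eta_1,\ \tau_2,\ \tilde\tau_2\otimes\eta_2$. For large $T$ we have
\[
L^T(s,\pi\otimes\tau_j\otimes\tilde\tau_j\otimes\eta_j)=L^T(s,\pi\otimes\Pi_j)\,L^T(s,\pi\otimes\eta_j),
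\]
and both factors on the right are entire.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: twists}]
Choose a group $Y=\{1,\eta,\eta',\eta\eta'\}$ of order four, consisting of characters of order at most two and containing $\eta_1\eta_2$ and $\eta_1\eta_3$. Let $E/F$ be the quadratic extension attached to $\eta$, with conjugation $c$, and write $C_E,C_F$ for the idele class groups. The map $x\mapsto x/x^c$ embeds the compact group $C_E/C_F$ in $C_E$, and $\eta'\circ N_{E/F}$ is a non-trivial character of $C_E/C_F$. So there is a Hecke character $\alpha$ of $E$ with $\alpha/\alpha^c=\eta'\circ N_{E/F}$. Its automorphic induction $\tau$ is cuspidal, and
\[
L^T(s,\pi\otimes\tau\otimes\tilde\tau\otimes\eta_1)=\prod_{\varepsilon\in Y}L^T(s,\pi\otimes\varepsilon\eta_1).
\]
The factors are entire and include the twists by $\eta_1,\eta_2,\eta_3$. We take $\pi_1=\tau$ and $\pi_2=\tilde\tau\otimes\eta_1$, build $\pi_3,\pi_4$ from $\eta_4,\eta_5,\eta_6$ in the same way, and apply Theorem \ref{Thm: main}.
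\end{proof}

\section{Continuous term}
Here we show that the discrete part of \eqref{eq: spectral} cannot cancel the continuous part. Recall that $\Xi$ consists of the Hecke characters which are trivial on $F_v^\times$ for all $v\in\Sigma$.

\begin{proposition}\label{Prop: continuous}
Let $u\in V$ and let $\chi$ be a Hecke character. Then $t\mapsto\cP^{\xi\chi_t}(u)$ is identically zero for all but finitely many $\xi\in\Xi$. If $\cP(g_{13}u)=0$ for all $g\in G_\Sigma$, then
\[
\sum_{\xi\in\Xi}\cP^{\xi\chi_t}(u)=0\qquad\text{for all }t\in\R .
\]
\end{proposition}

We first determine which representations in $L^2(\omega)$ have the same $\Sigma$-component as $\cI(\chi_t)$.

\begin{lemma}\label{Lem: countable}
There is a countable set $E\subset\R$ such that for $t\notin E$
\begin{enumerate}
\item[(i)] $\cI(\chi_t)_\Sigma$ is not the $\Sigma$-component of a representation in the discrete spectrum of $L^2(\omega)$,
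\item[(ii)] the Hecke characters $\mu$ with $\cI(\mu)_\Sigma\cong\cI(\chi_t)_\Sigma$ are exactly $\xi\chi_t$ and $(\xi\chi_t)^*$ with $\xi\in\Xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Sigma$ contains an archimedean place, the map $t\mapsto\cI(\chi_t)_\Sigma$ is at most two-to-one. The discrete spectrum is countable, which proves (i).

The characters listed in (ii) clearly have the stated property. Conversely, if $\cI(\mu)_\Sigma\cong\cI(\chi_t)_\Sigma$, then at each $v\in\Sigma$ the character $\mu$ agrees with $\chi_t$ or with $(\chi_t)^*$. If the same alternative holds at all these places, then $\mu$ is of the required form. Otherwise $\mu$ agrees with $\chi_t$ at some $v$ and with $(\chi_t)^*$ at some $w$. Write $\mu=\mu'\lvert\cdot\rvert^{ir}$, where $\mu'$ belongs to a fixed countable set of representatives for the lines. Then
\[
\lvert\cdot\rvert_v^{i(t-r)}=\mu'_v/\chi_v,\qquad\lvert\cdot\rvert_w^{i(t+r)}=\chi^*_w/\mu'_w .
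\]
These equations confine $t-r$ and $t+r$, and hence $t$, to a countable set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: continuous}]
Write $u$ as a finite sum of pure tensors. Let $\Phi_j$ be the product of the first and third factors of the $j$-th tensor, and $\Psi_j$ the product of the other two. The $\Phi_j$ are fixed by an open compact subgroup of the finite adelic group. Hence $\cP^\mu(u)=0$ unless the conductor of $\mu$ divides a fixed ideal. The elements of $\Xi$ are ray class characters, and only finitely many have bounded conductor. This proves the first assertion.

Now assume that $\cP(g_{13}u)=0$ for all $g\in G_\Sigma$. On bounded operators of $L^2(\omega)$ consider the weakly continuous functional
\[
\Lambda(A)=\sum_j\int_\X(A\Phi_j)\,\Psi_j .
\]
It vanishes on $R(G_\Sigma)$, and therefore on the von Neumann algebra generated by $R(G_\Sigma)$. The group $G_\Sigma$ is of type I. So for every Borel subset $\mathcal{B}$ of its unitary dual, this algebra contains the projection $A_{\mathcal{B}}$ onto the part of $L^2(\omega)$ whose $\Sigma$-components lie in $\mathcal{B}$; see \cite[Chapter 8]{Dix}. Thus $\Lambda(A_{\mathcal B})=0$. In other words, the representations in \eqref{eq: spectral} with $\Sigma$-component in $\mathcal B$ contribute zero to $\cP(u)$.

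An equality $\xi\chi_t=(\xi'\chi_{t'})^*$ with $\xi,\xi'\in\Xi$ determines $t+t'$, as one sees at an archimedean place. Hence there is a $t_0$ such that the characters $\xi\chi_t$ and $(\xi\chi_t)^*$, for $\xi\in\Xi$ and $t>t_0$, are all distinct. Let $J\subset(t_0,\infty)\setminus E$ be a bounded Borel set and take $\mathcal B=\{\cI(\chi_t)_\Sigma:t\in J\}$. By Lemma \ref{Lem: countable} and the symmetry $\cP^{\mu^*}=\cP^\mu$, the equation $\Lambda(A_{\mathcal B})=0$ becomes
\[
\int_J\sum_{\xi\in\Xi}\cP^{\xi\chi_t}(u)\dd t=0 .
\]
So the integrand vanishes for almost all $t>t_0$. It is real-analytic by \eqref{eq: factorisation}, and therefore it vanishes for all $t$.
\end{proof}

\begin{remark}\label{Rem: plus}
Let $F=\Q$, $\Sigma=\{\infty\}$ and $\omega=1$, and assume only that $\cP(g_{13}u)=0$ for $g\in G^+$. Every Hecke character has the form $\xi\lvert\cdot\rvert^{it}$ with $\xi$ of finite order. The restriction of $\cI(\xi\lvert\cdot\rvert^{it})_\infty$ to $G^+$ is irreducible, and two such restrictions are equivalent exactly when the values of $\lvert t\rvert$ agree. The same proof then shows that the sum of $\cP^{\xi\lvert\cdot\rvert^{it}}(u)$ over all $\xi$ of finite order vanishes for every $t$.
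\end{remark}

\section{Hecke weights}
Let $p\notin\Sigma$ be a place. We study the effect on $\cP_p^\chi$ of applying $\mathrm{T}_p$ to the first two factors.

\begin{proposition}\label{Prop: Hecke}
Let $\bW$ be a tensor of spherical vectors at $p$.
\begin{enumerate}
\item[(i)] If $\chi_p$ is ramified, then $\cP_p^\chi((\mathrm{T}_p)_{12}\bW)=\cP_p^\chi(\bW)=0$. If $\chi_p$ is unramified, then
\[
\cP_p^\chi\big((\mathrm{T}_p)_{12}\bW\big)=\rho_p(\chi)\,\cP_p^\chi(\bW),
\]
where $\rho_p$ is given by \eqref{eq: rho}. The function $t\mapsto\rho_p(\chi_t)$ is real-analytic.
\item[(ii)] Let $\chi$ be a Hecke character. For infinitely many $p$, the function $t\mapsto\rho_p(\chi_t)$ is not constant.
\item[(iii)] Let moreover $\xi$ be a Hecke character of finite order which is ramified at some place outside $\Sigma$. For infinitely many $p$, the function $t\mapsto\rho_p(\chi_t)-\rho_p(\xi\chi_t)$ is not identically zero.
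\end{enumerate}
\end{proposition}

\subsection{Local calculations}
We use the notation of Section \ref{sec: central}. Put $m_i=m(\tau_i)$ and
\[
A_p=m_1m_2+m_3m_4,\qquad B_p=m_1m_4+m_2m_3 .
\]
For unramified $\chi_p$, let $z=\chi_p^0(\varpi_p)$ and define
\begin{equation}\label{eq: rho}
\rho_p(\chi)=\frac{A_p-B_p\,m}{1-m^2},\qquad m=\kappa_p(z+z^{-1}).
\end{equation}
Since $\lvert z\rvert=1$, we have $\lvert m\rvert<1$ by \eqref{eq: m}. In particular $\rho_p(\chi_t)$ is real-analytic in $t$.

\begin{proof}[Proof of Proposition \ref{Prop: Hecke} (i)]
We may assume that all central characters are trivial. Write $K=K_p$ and $b=a(\varpi_p)$. The form $\cP_p^\chi$ is invariant under the diagonal action of $K$, and $W_3,W_4$ are spherical. Therefore
\[
\cP_p^\chi\big((\mathrm{T}_p)_{12}\bW\big)=(f,f'),\qquad f=Z_\chi(bW_1,W_3),\quad f'=Z_{\chi^{-1}}(bW_2,W_4).
\]
The vector $f$ is fixed by the Iwahori subgroup $K\cap bKb^{-1}$. If $\chi$ is ramified, then $\cI(\chi)$ has no non-zero Iwahori-fixed vector. In that case $f=Z_\chi(W_1,W_3)=0$, which proves the first claim.

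Let $\chi$ be unramified. Choose spherical vectors $e\in\cI(\chi)$ and $e'\in\cI(\chi)^\vee$ with $(e,e')=1$. Then $Z_\chi(W_1,W_3)=\gamma e$ and $Z_{\chi^{-1}}(W_2,W_4)=\gamma'e'$, where $\gamma\gamma'=\cP_p^\chi(\bW)$. Since $b^{-1}\in KbK$ in $\Gb(F_p)$, we have $(be,e')=(e,be')=m$. So the matrix of pairings between $e,be$ and $e',be'$ is
\[
M=\begin{pmatrix}1&m\\m&1\end{pmatrix}.
\]
It is invertible, and hence $e,be$ is a basis of the two-dimensional space of Iwahori-fixed vectors.

Averaging over $K$ sends $Z_\chi(bW_1,W_3)$ to $m_1\gamma e$ and $Z_\chi(W_1,b^{-1}W_3)$ to $m_3\gamma e$. This gives
\[
(f,e')=m_1\gamma,\qquad(f,be')=\big(Z_\chi(W_1,b^{-1}W_3),e'\big)=m_3\gamma .
\]
In the same way $(e,f')=m_2\gamma'$ and $(be,f')=m_4\gamma'$. Expanding $f$ in the basis $e,be$, we conclude that
\[
(f,f')=\gamma\gamma'\begin{pmatrix}m_2&m_4\end{pmatrix}M^{-1}\begin{pmatrix}m_1\\m_3\end{pmatrix}=\gamma\gamma'\,\frac{A_p-B_pm}{1-m^2}.\qedhere
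\]
\end{proof}

\subsection{Global conclusion}
The weight $\rho_p$ is useful when $B_p\neq0$. We find such places by the method which Jacquet and Shalika \cite{JS} used for strong multiplicity one.

\begin{lemma}\label{Lem: primes}
There are infinitely many $p$ with $B_p\ne0$. If $\xi$ is as in Proposition \ref{Prop: Hecke} (iii), then infinitely many of them satisfy $\xi_p(\varpi_p)\neq1$.
\end{lemma}
\begin{proof}
By Ramakrishnan \cite{Ram00}, the functorial product of two unitary cuspidal representations of $G(\A)$ is automorphic on $\GL(4)$. It is an isobaric sum of unitary cuspidal representations, and it is unramified wherever both factors are. Consider
\[
\Pi=(\pi_1\boxtimes\pi_4)\boxplus\big((\pi_2\boxtimes\pi_3)\otimes\omega_1\omega_4\big),
\]
and let $a_p$ be the sum of its Satake parameters at $p\notin\Sigma$. Since $\nu_2\nu_3=(\nu_1\nu_4)^{-1}$, we have
\[
a_p=(\nu_1\nu_4)(\varpi_p)\,\kappa_p^{-2}B_p .
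\]

Let $\varepsilon$ be a Hecke character of finite order, unramified outside a finite set $T\supset\Sigma$. For real $s\to1^+$,
\begin{equation}\label{eq: log L}
\log\big\lvert L^T(s,\Pi\otimes\tilde\Pi\otimes\varepsilon)\big\rvert=\sum_{p\notin T}\frac{\lvert a_p\rvert^2\,\mathrm{Re}\,\varepsilon_p(\varpi_p)}{q_p^s}+O(1).
\end{equation}
Indeed, the higher prime powers contribute $O(\sum_p\sum_{k\geq2}q_p^{-k(1-4\theta)})$, and this converges because $2(1-4\theta)=9/8$.

For unitary cuspidal $\tau,\tau'$, the function $L^T(s,\tau\otimes\tilde\tau')$ has a pole at $s=1$ if $\tau\cong\tau'$, and otherwise it is finite and non-zero there \cite{JS,Sha}. So \eqref{eq: log L} tends to $+\infty$ when $\varepsilon=1$, which proves the first assertion. When $\varepsilon=\xi$ it stays bounded. This is because the cuspidal summands of $\Pi$ are unramified outside $\Sigma$, whereas their twists by $\xi$ are not. Subtracting the two cases, we get
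\[
\sum_{p\notin T}\frac{\lvert a_p\rvert^2\,(1-\mathrm{Re}\,\xi_p(\varpi_p))}{q_p^s}\longrightarrow+\infty ,
\]
and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: Hecke} (ii), (iii)]
Take $p$ as in Lemma \ref{Lem: primes}, with $\chi$ (and $\xi$) unramified at $p$. Regard \eqref{eq: rho} as a rational function $r(z)$. Since $B_p\ne0$, we have $r(z)\sim B_p/(\kappa_pz)$ as $z\to\infty$. Hence $r$ is not constant, and $r(\zeta z)\not\equiv r(z)$ for $\zeta=\xi_p(\varpi_p)\neq1$. As $t$ varies, the parameter $z$ of $\chi_t$ covers the unit circle, and the parameter of $\xi\chi_t$ is $\zeta z$. Both claims follow.
\end{proof}

\section{Local supercuspidal weight}
\begin{proposition}\label{Prop: supercuspidal}
Let $v$ be a finite place at which all $\pi_i$ are unramified, and let $\sigma$ be an irreducible supercuspidal representation of $\Gb(F_v)$. There are a function $h\in C_c^\infty(\Gb(F_v))$, a pure tensor $\bW$ and a unitary character $\chi$ of $F_v^\times$ such that $h$ annihilates every irreducible unitary representation other than $\sigma$, and
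\[
\cP_v^\chi(h_{12}\bW)\neq0 .
\]
\end{proposition}

By Section \ref{sec: central} we may work with the representations $\tau_i$ of $\Gb(F_v)$. We omit $v$ from $q_v,\varpi_v,K_v,\psi_v$, write $N\backslash\Gb$ for the local quotient, and put $\lambda_i=\lambda(\tau_i)$. For $\alpha\in F_v\setminus\{0,-1\}$ we define a trilinear form on $\cW(\tau_1)\times\cW(\tau_2)\times\cW(\sigma)$ by
\[
J_{12}^\alpha(W_1,W_2,W)=\int_{N\backslash\Gb}W_1(a(\alpha)g)\,W_2(g)\,W(a(-1-\alpha)g)\dd g .
\]
The integrand is left $N$-invariant and has compact support. We define $J_{34}^\alpha$ by the same formula, with $\tau_3,\tau_4$ in place of $\tau_1,\tau_2$.

\begin{lemma}\label{Lem: common alpha}
There is an $\alpha$ for which $J^\alpha_{12}$ and $J^\alpha_{34}$ are both non-zero, provided that $\lambda_1\ne0$, or $\lambda_3\neq0$, or $\lambda_1=\lambda_2=\lambda_3=\lambda_4=0$.
\end{lemma}
\begin{proof}
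Fix $W_1,W_2,W$, and for $n\geq1$ put
\[
x_n=q^{n/2}J_{12}^{\varpi^n}(W_1,W_2,W),\qquad w_n(g)=q^{n/2}W_1(a(\varpi^n)g).
\]
The Kirillov functions of the finitely many $K$-translates of $W$ are locally constant with compact support in $F_v^\times$. So for large $n$ we may replace $1+\varpi^n$ by $1$, and
\[
x_n=\int_K\int_{F_v^\times}w_n(a(y)k)\,W_2(a(y)k)\,W(a(-y)k)\,\frac{\mathrm{d}^\times y}{\lvert y\rvert}\dd k ,
\]
with $y$ confined to a fixed compact set. By \eqref{eq: recurrence},
\begin{equation}\label{eq: x recurrence}
x_{n+1}+x_{n-1}=\lambda_1x_n\qquad\text{for all large }n .
\end{equation}

We claim that the vectors can be chosen so that $x_n$ is not eventually zero. Write $\lambda_1=z+z^{-1}$ and let $\mu$ be the unramified quasi-character with $\mu(\varpi)=z$. By \eqref{eq: recurrence}, the quantity
\[
f(g)=z^{-n}\big(w_{n+1}(g)-z^{-1}w_n(g)\big)
\]
does not depend on $n$ once $n$ is large. It satisfies $f(n(x)a(y)g)=\mu(y)\lvert y\rvert^{1/2}f(g)$. Thus $W_1\mapsto f$ intertwines $\tau_1$ with the representation induced from $(\mu,\mu^{-1})$. This map is non-zero, because every solution of \eqref{eq: recurrence} occurs. The induced representation is irreducible, because $\tau_1$ is generic and unramified, and so the map is onto. For large $n$ we have
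\[
x_{n+1}-z^{-1}x_n=z^n\int_Kf(k)\left(\int_{F_v^\times}W_2(a(y)k)\,W(a(-y)k)\,\mu(y)\lvert y\rvert^{-1/2}\dd^\times y\right)\mathrm{d}k .
\]
The inner integral is a vector of the dual induced representation. It is non-zero at $k=1$ if $W_2$ and $W$ both have Kirillov function $\mathbf 1_{\oo_v^\times}$. Its pairing with a suitable $f$ is then non-zero, which proves the claim.

In the same way, $J_{34}$ gives a sequence $x'_n$ which is not eventually zero and satisfies \eqref{eq: x recurrence} with $\lambda_3$. By the recurrences, neither sequence has two consecutive zeros at large indices.

Suppose that $\lambda_1\ne0$. If $x_n=0$ for some large $n$, then $x_{n+1}\neq0$ and $x_{n+2}=\lambda_1x_{n+1}\ne0$. So in any case $x$ is non-zero at two consecutive large indices, and $x'$ is non-zero at one of them. This gives the required $\alpha=\varpi^n$. The case $\lambda_3\neq0$ is symmetric. Finally, if all $\lambda_i$ vanish, then the $\tau_i$ are isomorphic. In that case $J_{12}^\alpha=J_{34}^\alpha$, and any $n$ with $x_n\neq0$ will do.
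\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: supercuspidal}]
Exchanging the indices $1\leftrightarrow2$ and $3\leftrightarrow4$ replaces $\cP_v^\chi$ by $\cP_v^{\chi^{-1}}$ and commutes with $h_{12}$. We may therefore assume that the hypothesis of Lemma \ref{Lem: common alpha} holds.

For $\alpha\in F_v^\times$ put
\[
U(g)=W_1(a(\alpha)g)\,W_2(g),\qquad U'(g)=W_3(a(-\alpha)g)\,W_4(a(-1)g),
\]
and define a linear form by
\[
\cQ_\alpha(\bW)=\int_{N\backslash\Gb}U(g)\,U'(g)\dd g .
\]
We write $g=a(y)k$ and substitute $\alpha\mapsto\alpha/y$. Comparing with \eqref{eq: local form}, we find that
\[
\int_{F_v^\times}\cQ_\alpha(\bW)\,\chi^{-1}(\alpha)\lvert\alpha\rvert^{-1/2}\dd^\times\alpha=\cP_v^\chi(\bW),
\]
where the multiple integral converges absolutely by \eqref{eq: Whittaker bound}. Thus $\chi\mapsto\cP_v^\chi(h_{12}\bW)$ is the Fourier transform on $F_v^\times$ of the locally constant integrable function $\lvert\alpha\rvert^{-1/2}\cQ_\alpha(h_{12}\bW)$. It suffices to make this function non-zero at one point.

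Take $\alpha$ from Lemma \ref{Lem: common alpha}, and put $\beta=1+\alpha$ and $\psi_\beta(x)=\psi(\beta x)$. By \eqref{eq: Whittaker bound}, the functions $U$ and $\overline{U'}$ lie in $\mathcal H=L^2(N\backslash\Gb,\psi_\beta)$, and the map $W_1\otimes W_2\mapsto U$ is equivariant. By uniqueness of Whittaker models, $\sigma$ occurs exactly once in $\mathcal H$, as the closure of $\cW(\sigma,\psi_\beta)$. For a unit vector $e\in\cW(\sigma,\psi_\beta)$, let
\[
h(g)=d_\sigma\,\overline{\langle R(g)e,e\rangle},
\]
where $d_\sigma$ is the formal degree. This function has compact support. By Schur orthogonality it annihilates every irreducible unitary representation other than $\sigma$, and it acts on $\mathcal H$ as the orthogonal projection onto $\C e$. Hence
\begin{equation}\label{eq: product}
\cQ_\alpha(h_{12}\bW)=\int_{N\backslash\Gb}U\,\overline e\cdot\int_{N\backslash\Gb}e\,U' .
\end{equation}

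Since $\overline\sigma\cong\sigma$, we can write $\overline e(g)=W(a(-\beta)g)$ and $e(g)=W'(a(\beta)g)$ with $W,W'\in\cW(\sigma)$. The first integral in \eqref{eq: product} is $J_{12}^\alpha(W_1,W_2,W)$. After the substitution $g\mapsto a(-1)g$, the second is $J^\alpha_{34}(W_3,W_4,W')$. By the choice of $\alpha$, we can fix $W_1,\dots,W_4$ so that each integral, as a function of $e$, vanishes only on a proper subspace of $\cW(\sigma,\psi_\beta)$. Any unit vector $e$ outside these two subspaces makes \eqref{eq: product} non-zero.
\end{proof}

\end{document}
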